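\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\fr}{\mathfrak}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Estimates for multiplicities]{Estimates for multiplicities of nontempered representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Since the work of Sarnak and Xue, lattice point counts have been used to bound the multiplicities of nontempered representations of a semisimple Lie group $G$ in $L^2(\Gamma\backslash G)$, for cocompact $\Gamma$.
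The bounds obtained in this way apply either to one representation at a time or to the family of spherical representations.
Golubev and Kamber conjectured that their weak injective radius property also implies the general density hypothesis, which concerns all representations together.
We prove this for every connected semisimple Lie group with finite centre, with an explicit polynomial dependence on the infinitesimal character.
The proof combines a mean square estimate that does not depend on $K$-types with a lower bound that is uniform over the unitary dual.
As an application, we show that the density hypothesis for all representations is equivalent to that for the bounded eigenvalues of the Laplacian on functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a noncompact connected semisimple Lie group with finite centre, and let $K$ be a maximal compact subgroup.
If $\Gamma$ is a cocompact lattice in $G$, then the representation $\pi_\Gamma$ of $G$ on $L^2(\Gamma\backslash G)$ is a direct sum, in which each $\pi$ in the unitary dual $\widehat G$ occurs with a finite multiplicity $m(\pi,\Gamma)$.
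The more slowly the matrix coefficients of $\pi$ decay, the smaller this multiplicity is expected to be.

We attach two numbers to $\pi$.
The first, $p(\pi)\in[2,\infty]$, is the infimum of those $p\geq2$ for which the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$.
The second, $c(\pi)$, is one plus the norm of the infinitesimal character of $\pi$.
We also use the length $|g|\coloneqq2\rho(H)$, where $g\in K\exp(H)K$, $H$ lies in the closed positive Weyl chamber, and $\rho$ is half the sum of the positive restricted roots.
Fix a cocompact lattice $\Gamma_0$ and a sequence of subgroups $\Gamma_i$ of finite index $V_i$, and put
\[
\cN_i(t)\coloneqq\frac1{V_i}\sum_{y\in\Gamma_i\backslash\Gamma_0}\#\{\gamma\in\Gamma_i:|y^{-1}\gamma y|\leq t\}.
\]
The sequence has the \emph{weak injective radius property} with parameter $\alpha\in(0,1]$ if, for every $\varepsilon>0$,
\begin{equation}\label{eq:WIR}
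\cN_i(t)\leq C_\varepsilon V_i^{\varepsilon}\,\e^{t/2}
\qquad\forall i\quad\forall t\in[0,2\alpha\log V_i].
\end{equation}
We shall show that \eqref{eq:WIR} is equivalent to the estimate
\begin{equation}\label{eq:main}
\sum_{\substack{c(\pi)\leq R\\ p(\pi)\geq p}} m(\pi,\Gamma_i)
\leq C_\varepsilon R^{d}\,V_i^{1-\alpha(1-2/p)+\varepsilon},
\qquad d\coloneqq\frac{\dim\fr g+\rank\fr g_\C}{2},
\end{equation}
for all $i$, all $R\geq1$, all $p\in[2,\infty]$ and all $\varepsilon>0$.

The link between decay and multiplicity goes back to DeGeorge and Wallach \cite{DW}.
Sarnak and Xue \cite{SX} conjectured that $m(\pi,\Gamma_i)=O(V_i^{2/p(\pi)+\varepsilon})$ for principal congruence subgroups and fixed $\pi$.
In real rank one they reduced this to a lattice point count, which is essentially \eqref{eq:WIR} with $\alpha=1$.
A bound for each fixed $\pi$ says little about a complementary series, however, since the members of it that occur may change with $i$.

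Golubev and Kamber \cite{GK} therefore studied two hypotheses about families.
The \emph{spherical density hypothesis} is \eqref{eq:main} for the representations with a nonzero $K$-fixed vector, any power of $R$ being allowed.
The \emph{general density hypothesis} is the corresponding bound for the representations in an arbitrary precompact subset of $\widehat G$, with a constant that depends on the subset.
They showed that the spherical hypothesis implies \eqref{eq:WIR}, and conjectured that \eqref{eq:WIR} implies both hypotheses (see \cite[Conjecture 1.7]{GK}).
They proved this for $p$-adic groups.
For real groups, they obtained the bound for a fixed $\pi$, and the spherical hypothesis in rank one.
Recently Lutsko \cite{Lutsko} established the spherical hypothesis in every rank, by means of a lower bound for spherical functions that is uniform near the walls.
As far as we know, the general hypothesis has remained open for real groups.
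The difficulty is that asymptotic expansions are not uniform in $\pi$: exponents may collide and their coefficients may become small.

Our purpose is to prove the conjecture in full, in the stronger form \eqref{eq:main}.
The starting point is an idea of Bruno, Cowling, Nicola and Tabacco \cite{BCNT}, inspired by Haagerup \cite{Haagerup} and extended by Cowling \cite{Cowling}.
Pointwise bounds for matrix coefficients deteriorate as the $K$-types grow, but the mean square over a double coset $KaK$ may be bounded for all vectors with a single constant.
We prove an estimate of this kind for $\pi_\Gamma$, with Hilbert--Schmidt operators in place of pairs of vectors.
In dual form, it applies to every test function supported near $KaK$, and involves only the $L^2$ norm of that function.

This frees us to use test functions that are sharply localised and far from $K$-invariant.
We choose them so that $\pi(f)$ becomes a transfer operator on a flag manifold, whose norm may be bounded below without any asymptotic expansion.
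The model is the Hecke operator of a contracting element in Casselman's theory of $p$-adic Jacquet modules \cite{Casselman}.
Archimedean substitutes for congruence subgroups, with scales like ours, were used by Jana and Nelson \cite{JN}, and invariant cones are a standard tool for transfer operators (see, for example, \cite{Liverani}).

The paper is organised as follows.
Section 2 collects what we need about the unitary dual.
Section 3 contains the lower bound.
In Section 4 we prove the mean square estimate and derive a bound for multiplicities that holds for every cocompact lattice.
In Section 5 we apply this to the density hypotheses.

The notation $A\lesssim B$ means that $A\leq CB$, where $C$ depends only on $G$ and its Haar measure unless we say otherwise.

\section{The unitary dual}

Let $\fr g=\fr k+\fr p$ be the Cartan decomposition; all norms on $\fr g$ and its dual come from the Killing form and the Cartan involution.
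Fix a maximal abelian subspace $\fr a_0$ of $\fr p$ and simple restricted roots $\beta_1,\dots,\beta_r$.
Let $H_1,\dots,H_r$ be the dual basis of $\fr a_0$; it generates the closed positive chamber $\fr a_0^+$.
We write $a^\nu$ for $\e^{\nu(\log a)}$.

The length $|\cdot|$ is symmetric and subadditive, since it is the logarithm of the operator norm in an exterior power of the adjoint representation.
Harish-Chandra's function $\Xi$ satisfies
\begin{equation}\label{eq:Xi}
\Xi(g)\lesssim(1+|g|)^{n_0}\e^{-|g|/2}
\end{equation}
for some $n_0$.
By \cite[Theorem 2]{CHH}, if $u,v\in L^2(G)$ are left $K$-invariant, then
\begin{equation}\label{eq:CHH}
\Bigl|\int_G u(hg)v(g)\dd g\Bigr|\leq\Xi(h)\|u\|_2\|v\|_2\qquad\forall h\in G.
\end{equation}

If $Q=MAN$ is the Langlands decomposition of a standard parabolic subgroup, we write $\bar N$ for the opposite of $N$, and put $L\coloneqq MA$, $K_M\coloneqq K\cap M$ and $\fr p_M\coloneqq\fr p\cap\fr m$.
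The case $Q=G$ is allowed.
The subspace of a representation space $\cH$ that is isotypic for $\mu\in\widehat{K_M}$ is denoted by $\cH[\mu]$.

\subsection{The Langlands data}
Let $\pi\in\widehat G$ act on $\cH$, and let $\cH^\infty$ be the space of smooth vectors.
There are a standard parabolic subgroup $Q=MAN$, a discrete series representation $\tau$ of $M$ on a Hilbert space $\cK$, and $\nu\in\fr a_\C^*$, with the following properties.
Here $\lambda_\pi$ is $\Re\nu$, extended by zero on $\fr a_0\cap\fr m$, and $\eta(ma)\coloneqq a^{\nu-\rho}\tau(m)$.
\begin{itemize}
\item[(a)] The functional $\lambda_\pi$ is dominant, and in particular nonnegative on $\fr a_0^+$.
There is a nonzero continuous linear map $\ell\colon\cH^\infty\to\cK$ such that
\[
\ell(\pi(\bar nl)v)=\eta(l)\ell(v)\qquad\forall\bar n\in\bar N\quad\forall l\in L\quad\forall v\in\cH^\infty.
\]
\item[(b)] $\max_j\lambda_\pi(H_j)/\rho(H_j)=1-2/p(\pi)$.
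\item[(c)] $c(\pi)=1+(|\Lambda|^2+|\nu|^2)^{1/2}$, where $\Lambda$ is a Harish-Chandra parameter of $\tau$.
\end{itemize}
These facts are standard.
The Langlands classification, the embedding of tempered representations in representations induced from discrete series, and induction in stages embed the Harish-Chandra module of $\pi$ in the representation induced from $\tau\otimes\e^\nu$ on $MA\bar N$; see \cite[Chapter 5]{Wallach1}.
The embedding extends continuously to $\cH^\infty$ by the Casselman--Wallach theorem \cite[Chapter 11]{Wallach2}, and $\ell$ is evaluation at the identity.
This gives (a) and (c).
For (b), see \cite[Theorem 8.48 and Proposition 8.61]{Knapp}.
We fix one such set of data for each $\pi$.

If $\pi$ is spherical, we denote its spherical function by $\varphi_\pi$ and its Laplace eigenvalue by $E(\pi)$.
Then $c(\pi)^2\lesssim1+E(\pi)$, because $\lambda_\pi$ is bounded.
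Further, by (b) and \cite[Proposition 7.15]{Knapp},
\begin{equation}\label{eq:spherical}
|\varphi_\pi(g)|\leq\Xi(g)\,\e^{(1-2/p(\pi))|g|/2}\qquad\forall g\in G.
\end{equation}

\subsection{The minimal types}
Vectors of minimal type in a discrete series vary much more slowly along $\fr p_M$ than the size of the parameter would suggest.

\begin{lemma}\label{lem:type}
To each discrete series representation $\tau$ of $M$ we may assign a $K_M$-type $\mu$ of $\tau$ in such a way that, if $R\geq1$ and $|\Lambda|\leq R$, then
\[
\|\mathrm d\tau(W)u\|\lesssim R\,|W|\,\|u\|
\qquad\text{and}\qquad
\|\mathrm d\tau(X)u\|\lesssim R^{1/2}|X|\,\|u\|
\]
for all $u\in\cK[\mu]$, $W\in\fr m$ and $X\in\fr p_M$.
The dimensions of the distinct types $\mu$ that arise when $|\Lambda|\leq R$ have sum $O(R^{(\dim K_M+\rank K_M)/2})$.
\end{lemma}

\begin{proof}
The restriction of $\tau$ to the identity component of $M$ is a finite sum of discrete series representations.
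Choose one, with Harish-Chandra parameter $\Lambda$.
By \cite[Theorem 9.20]{Knapp}, it contains the representation of the identity component $K_M^0$ with highest weight $\Lambda+\rho_n-\rho_c$, where $\rho_n$ and $\rho_c$ are the half sums of the noncompact and compact roots that are positive on $\Lambda$.
Let $\mu$ be a $K_M$-type of $\tau$ that contains this representation.

Take orthonormal bases $\{Y_k\}$ of $\fr k\cap\fr m$ and $\{X_k\}$ of $\fr p_M$.
The Casimir elements $-\sum Y_k^2$ and $\sum X_k^2-\sum Y_k^2$ are invariant under $K_M$ and $M$ respectively.
They act on $\cK[\mu]$ by the scalars $|\Lambda+\rho_n|^2-|\rho_c|^2$ and $|\Lambda|^2-|\rho_n+\rho_c|^2$.
Hence, for a unit vector $u$ in $\cK[\mu]$,
\[
\sum_k\|\mathrm d\tau(Y_k)u\|^2\lesssim R^2
\qquad\text{and}\qquad
\sum_k\|\mathrm d\tau(X_k)u\|^2=2\langle\Lambda,\rho_n\rangle+O(1)\lesssim R.
\]

There are $O(R^{\rank K_M})$ irreducible representations of $K_M^0$ with highest weight $O(R)$, and each has dimension $O(R^{(\dim K_M-\rank K_M)/2})$, by Weyl's formula.
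Every $\mu$ that arises occurs in the representation of $K_M$ induced from one of these, and $K_M^0$ has finite index in $K_M$.
\end{proof}

We write $\widehat G(Q,\mu,R)$ for the set of $\pi\in\widehat G$ with $c(\pi)\leq R$ to which the parabolic subgroup $Q$ and the type $\mu$ have been assigned, and put
\[
\kappa(Q)\coloneqq\dim N+\dim A+\tfrac12\dim\fr p_M.
\]
Clearly $\kappa(Q)\leq\dim G/K$.
If $M$ has a discrete series, then $\rank K_M+\dim A=\rank\fr g_\C$, and so
\begin{equation}\label{eq:exponents}
\kappa(Q)+\tfrac12(\dim K_M+\rank K_M)=d.
\end{equation}

\section{Estimates from below}

In this section we construct one test function that detects every representation in $\widehat G(Q,\mu,R)$ at the rate predicted by its Langlands parameter.

\begin{theorem}\label{thm:lower}
There are a compact set $\Omega\subset G$ and a number $t_0>0$, depending only on $G$, with the following property.
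Let $Q=MAN$ be a standard parabolic subgroup, $\mu\in\widehat{K_M}$ and $R\geq1$.
Suppose that $a\in A$ and that $\beta(\log a)\geq t_0$ for all roots $\beta$ of $\fr a$ in $\fr n$.
Then there exists $f\in C_c^\infty(G)$, supported in $\Omega a\Omega$, such that
\begin{equation}\label{eq:L2}
\|f\|_2^2\lesssim(\dim\mu)^2R^{\kappa(Q)}a^{-2\rho}
\end{equation}
and, for all $\pi\in\widehat G(Q,\mu,R)$,
\begin{equation}\label{eq:lower}
\|\pi(f)\|\geq\tfrac34\,a^{\lambda_\pi-\rho}
\qquad\text{and}\qquad
\|\pi(f)\|_{\HS}^2\geq\tfrac12(\dim\mu)\,a^{2\lambda_\pi-2\rho}.
\end{equation}
\end{theorem}

\begin{proof}
There are finitely many standard parabolic subgroups, so we may fix $Q$.
Choose a smooth compactly supported probability density $\psi$ on $N$ that is invariant under conjugation by $K_M$.
Choose also a compact set $U\subset N$ whose interior contains the support of $\psi$.
Let $\delta\in(0,1)$ be a constant, to be fixed below.
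On each of $\bar{\fr n}$, $\fr p_M$ and $\fr a$, take a smooth radial probability density supported in the unit ball.
Dilate these to obtain probability densities $\phi_1$, $\phi_2$ and $\phi_3$ supported in the balls of radii $\delta/R$, $\delta/R^{1/2}$ and $\delta/R$ respectively.

Let $\omega$ be the image of the measure $\phi_1(Y)\phi_2(X)\phi_3(Z)\psi(n)\dd Y\dd X\dd Z\dd n$ under the map
\[
(Y,X,Z,n)\mapsto\exp(Y)\exp(X+Z)\,a\,n.
\]
This probability measure is invariant under conjugation by $K_M$.
Let $e_\mu$ be the measure $(\dim\mu)\overline{\chi_\mu(k)}\dd k$ on $K_M$, where $\chi_\mu$ is the character of $\mu$ and $\mathrm dk$ is normalised.
We define $f$ to be the density of $e_\mu*\omega$.

To see that this makes sense, use the coordinates $\exp(Y)\,k\exp(X+Z)\,a\,n$ on the open set $\bar NLN$.
Since $\phi_1$ is radial, $e_\mu*\omega$ is given in these coordinates by
\[
(\dim\mu)\overline{\chi_\mu(k)}\,\phi_1(Y)\phi_2(X)\phi_3(Z)\psi(n)\dd Y\dd k\dd X\dd Z\dd n.
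\]
Haar measure is $a^{2\rho}J(X,Z)\dd Y\dd k\dd X\dd Z\dd n$, where $J$ is smooth, positive and independent of $a$.
Thus $f$ is smooth, and it is supported in $\Omega a\Omega$ for a fixed compact set $\Omega$.
Moreover
\[
\|f\|_2^2\lesssim a^{-2\rho}(\dim\mu)^2\|\phi_1\|_2^2\|\phi_2\|_2^2\|\phi_3\|_2^2,
\]
which gives \eqref{eq:L2} once $\delta$ has been fixed.

Now take $\pi\in\widehat G(Q,\mu,R)$, with data $\tau$, $\nu$, $\eta$ and $\ell$, and put $S\coloneqq\pi(\omega)$.
Then $S$ commutes with $\pi(K_M)$ and preserves $\cH^\infty$.
The operator $\pi(f)$ coincides with $S$ on $\cH[\mu]$ and vanishes on the orthogonal complement.
For $v\in\cH^\infty$, define
\[
F_v(g)\coloneqq\ell(\pi(g)v),\qquad
I(v)\coloneqq\int_N\psi(n)F_v(n)\dd n,\qquad
\|v\|_U\coloneqq\sup_{x\in U}\|F_v(x)\|.
\]
We claim that, if $\delta$ is small enough and $t_0$ is large enough, depending only on $G$, then
\begin{equation}\label{eq:claim}
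\|a^{\rho-\nu}F_{Sv}(x)-I(v)\|\leq\tfrac18\|v\|_U
\qquad\forall x\in U\quad\forall v\in\cH^\infty\cap\cH[\mu].
\end{equation}

We first deduce \eqref{eq:lower} from the claim.
Call a vector $v\in\cH^\infty\cap\cH[\mu]$ \emph{good} if $0<\|v\|_U\leq2\|I(v)\|$.
If $v$ is good, then the values of $a^{\rho-\nu}F_{Sv}$ on $U$ lie within $\frac14\|I(v)\|$ of $I(v)$, and hence so does their mean $a^{\rho-\nu}I(Sv)$.
Therefore
\begin{equation}\label{eq:growth}
\|I(Sv)\|\geq\tfrac34a^{\lambda_\pi-\rho}\|I(v)\|
\qquad\text{and}\qquad
\|Sv\|_U\leq\tfrac54a^{\lambda_\pi-\rho}\|I(v)\|,
\end{equation}
and in particular $Sv$ is good.

Good vectors exist.
Indeed, the image of $\ell$ is a nonzero $M$-invariant subspace of $\cK$, so it is dense.
Since $\cK[\mu]\neq\{0\}$ and $\ell$ intertwines the actions of $K_M$, there is $v_0\in\cH^\infty\cap\cH[\mu]$ with $\ell(v_0)\neq0$.
The vector $v_j\coloneqq\pi(a^j)v_0$ also lies in this space, and
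\[
F_{v_j}(x)=a^{j(\nu-\rho)}F_{v_0}(a^{-j}xa^j)\qquad\forall x\in N.
\]
As $a^{-j}xa^j$ tends to the identity uniformly on $U$, the vector $v_j$ is good when $j$ is large.

The operator $\pi(f)$ is continuous from $\cH$ to $\cH^\infty$, so $I\circ\pi(f)$ is bounded from $\cH$ to $\cK$.
For a good vector $v$, iteration of \eqref{eq:growth} gives
\[
\bigl(\tfrac34a^{\lambda_\pi-\rho}\bigr)^j\|I(v)\|
\leq\|I(\pi(f)^jv)\|
\leq\|I\circ\pi(f)\|\,\|\pi(f)\|^{j-1}\|v\|
\qquad\forall j\geq1.
\]
We take $j$th roots and let $j$ tend to infinity.
The quantities over which we have no control, namely $\|I(v)\|$, $\|v\|$ and $\|I\circ\pi(f)\|$, disappear, and the first inequality of \eqref{eq:lower} follows.
Since $\pi(f)$ commutes with $\pi(K_M)$, it acts on $\cH[\mu]$ as the direct sum of $\dim\mu$ copies of one operator.
Hence $\|\pi(f)\|_{\HS}^2\geq(\dim\mu)\|\pi(f)\|^2$, which gives the second inequality.

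We now establish the claim.
The product map is a diffeomorphism of $\bar N\times L\times N$ onto an open set that contains the compact set $U$.
So, if $\delta$ is small, $x\in U$ and $|Y|\leq\delta/R$, then
\[
x\exp(Y)=\bar n'\,l'\,x'
\]
with $\bar n'\in\bar N$, $l'\in L$ and $x'\in N$.
The factors depend smoothly on $(x,Y)$, and $l'$ is the identity when $Y=0$.
Thus $x'$ stays in a fixed compact set, and $l'=\exp(W)$ with $W\in\fr l$ and $|W|\lesssim\delta/R$.
Write $b\coloneqq\exp(X+Z)$ and $y\coloneqq(ba)^{-1}x'(ba)$.
Then $x\exp(Y)\,b\,a\,n=\bar n'\,l'ba\,yn$, and property (a) shows that
\begin{equation}\label{eq:transfer}
a^{\rho-\nu}F_{Sv}(x)
=\iiint\phi_1(Y)\phi_2(X)\phi_3(Z)\,\eta(l'b)\Bigl(\int_N\psi(n)F_v(yn)\dd n\Bigr)\dd Y\dd X\dd Z.
\end{equation}

By the hypothesis on $a$, we have $|\log y|\lesssim\e^{-t_0}$.
If $t_0$ is large, then $\psi(y^{-1}\,\cdot\,)$ is supported in $U$ and is within $1/32$ of $\psi$ in $L^1(N)$.
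Consequently
\begin{equation}\label{eq:first}
\Bigl\|\int_N\psi(n)F_v(yn)\dd n-I(v)\Bigr\|\leq\tfrac1{32}\|v\|_U.
\end{equation}

Next, $\tau$ is unitary and $|\nu|\leq R$ by (c).
So $\|\eta(\exp W')\|\leq\e^{CR|W'_{\fr a}|}$ for all $W'\in\fr l$, where $W'_{\fr a}$ is the component of $W'$ in $\fr a$.
When $\delta$ is small, it follows that $\eta(\exp sW)$ and $\eta(\exp s(X+Z))$ have norm at most $\sqrt2$ for all $s\in[0,1]$.
In particular, $\|\eta(l'b)\|\leq2$.
For $u\in\cK[\mu]$, we integrate along these two one-parameter subgroups and use Lemma \ref{lem:type} to obtain
\begin{align*}
\|\eta(l'b)u-u\|
&\leq\|\eta(l')\|\,\|\eta(b)u-u\|+\|\eta(l')u-u\|\\
&\lesssim\bigl(R^{1/2}|X|+R|Z|+R|W|\bigr)\|u\|\lesssim\delta\|u\|.
\end{align*}
Now $I$ intertwines the actions of $K_M$, because $\psi$ is invariant under conjugation.
Hence $I(v)\in\cK[\mu]$, and also $\|I(v)\|\leq\|v\|_U$.
For small $\delta$, therefore,
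\begin{equation}\label{eq:second}
\|\eta(l'b)I(v)-I(v)\|\leq\tfrac1{16}\|v\|_U.
\end{equation}
Inserting \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:transfer}, we get \eqref{eq:claim}, and the theorem is proved.
\end{proof}

\begin{remark}
By the Cauchy--Schwarz inequality, Theorem \ref{thm:lower} provides unit vectors $v,w\in\cH$ such that
\[
\int_{\Omega a\Omega}|\langle\pi(g)v,w\rangle|^2\dd g\gtrsim(\dim\mu)^{-2}c(\pi)^{-\kappa(Q)}a^{2\lambda_\pi}.
\]
This is a lower counterpart to the estimates of \cite{BCNT} and \cite{Cowling}.
It holds for every $a$ allowed by the theorem, and not only asymptotically.
\end{remark}

\section{From mean squares to multiplicities}

Let $\Gamma$ be any cocompact lattice in $G$.
Define a positive Radon measure $\Theta_\Gamma$ on $G$, and a function $\Sigma_\Gamma$, by
\[
\int_Gu\dd\Theta_\Gamma\coloneqq\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}u(x^{-1}\gamma x)\dd x
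\qquad\text{and}\qquad
\Sigma_\Gamma(t)\coloneqq\int_{|h|\leq t}\Xi(h)\dd\Theta_\Gamma(h).
\]
The measure $\Theta_\Gamma$ is invariant under conjugation.
We enlarge the set $\Omega$ of Theorem \ref{thm:lower} so that it is a compact, symmetric, $K$-bi-invariant neighbourhood of the identity.

\begin{proposition}\label{prop:mean-square}
There is a constant $c_0$ such that
\[
\sum_{\pi\in\widehat G}m(\pi,\Gamma)\,\|\pi(f)\|_{\HS}^2\lesssim\Sigma_\Gamma(2|a|+c_0)\,\|f\|_2^2
\]
for all cocompact lattices $\Gamma$, all $a\in G$ and all continuous $f$ supported in $\Omega a\Omega$.
\end{proposition}

\begin{proof}
Put $B\coloneqq\Omega a\Omega$ and $B'\coloneqq\Omega^3a\Omega^3$.
The left hand side is $\|\pi_\Gamma(f)\|_{\HS}^2$, and $\pi_\Gamma(f)$ has kernel $\sum_\gamma f(x^{-1}\gamma y)$.
By the Cauchy--Schwarz inequality, the square of the modulus of this kernel is at most
\[
\sum_{\gamma\in\Gamma}|f(x^{-1}\gamma y)|^2\sum_{\gamma'\in\Gamma}\mathbf 1_B(x^{-1}\gamma'y).
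\]
We integrate, unfold the first sum, and substitute $y=xg$.
The result is
\begin{equation}\label{eq:unfolded}
\|\pi_\Gamma(f)\|_{\HS}^2\leq\int_B|f(g)|^2\,\Theta_\Gamma(Bg^{-1})\dd g.
\end{equation}

If $g,g'\in B$, then $g'=bgb'$ for some $b,b'\in\Omega^2$.
By conjugation invariance,
\[
\Theta_\Gamma(Bg^{-1})=\Theta_\Gamma(bBb'g'^{-1})\leq\Theta_\Gamma(B'g'^{-1}).
\]
Averaging over $g'$ gives
\[
\Theta_\Gamma(Bg^{-1})\leq\frac1{\vol(B)}\int_G\Bigl(\int_G\mathbf 1_{B'}(hg')\mathbf 1_B(g')\dd g'\Bigr)\dd\Theta_\Gamma(h).
\]
The inner integral vanishes unless $h\in B'B^{-1}$, in which case $|h|\leq2|a|+c_0$, where $c_0\coloneqq8\max_{b\in\Omega}|b|$.
By \eqref{eq:CHH}, it is at most $\Xi(h)(\vol(B')\vol(B))^{1/2}$.
Finally, $\Omega^3$ is covered by finitely many left translates of $\Omega$, and also by finitely many right translates, so $\vol(B')\lesssim\vol(B)$.
Thus $\Theta_\Gamma(Bg^{-1})\lesssim\Sigma_\Gamma(2|a|+c_0)$ for all $g\in B$, and we conclude by \eqref{eq:unfolded}.
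\end{proof}

By duality, the proposition says that
\[
\int_{\Omega a\Omega}|\tr(\pi_\Gamma(g)T)|^2\dd g\lesssim\Sigma_\Gamma(2|a|+c_0)\,\|T\|_{\HS}^2
\]
for all operators $T$ of finite rank on $L^2(\Gamma\backslash G)$.
When $T$ has rank one, this is a mean square estimate for arbitrary matrix coefficients, of the type introduced in \cite{BCNT}.
The absence of any loss for large $K$-types is what produces the exponent $d$ in the next result.

\begin{theorem}\label{thm:multiplicities}
There is a constant $c_1$ such that, for all cocompact lattices $\Gamma$, all $R\geq1$ and all $H\in\fr a_0^+$,
\[
\sum_{c(\pi)\leq R}m(\pi,\Gamma)\,\e^{2\lambda_\pi(H)}\lesssim R^d\,\Sigma_\Gamma(4\rho(H)+c_1).
\]
If the sum is restricted to the representations that contain a given $\sigma\in\widehat K$, then $d$ may be replaced by $\dim G/K$, with an implied constant that also depends on $\sigma$.
\end{theorem}

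\begin{proof}
Fix a standard parabolic subgroup $Q=MAN$, and write $H=H'+H''$, where $H'\in\fr a$ and $H''\in\fr a_0\cap\fr m$.
The simple roots of $M$ vanish on $H'$, so they are nonnegative on $H''$.
Hence $H''$ is a nonnegative combination of the simple coroots of $M$.
It follows that $\rho(H'')\geq0$, and that $\beta_j(H'')\leq0$ whenever $\beta_j$ is not a root of $M$.
Thus $H'\in\fr a_0^+$ and $\rho(H')\leq\rho(H)$.

Let $H_Q$ be the sum of those $H_j$ for which $\beta_j$ is not a root of $M$, and put $a\coloneqq\exp(H'+t_0H_Q)$.
Then $a$ satisfies the hypothesis of Theorem \ref{thm:lower}, and $2|a|+c_0\leq4\rho(H)+c_1$ for a suitable constant $c_1$.
If $\pi\in\widehat G(Q,\mu,R)$, then $\lambda_\pi(H'')=0$ and $\lambda_\pi(H_Q)\geq0$, so $a^{\lambda_\pi}\geq\e^{\lambda_\pi(H)}$.
We apply Proposition \ref{prop:mean-square} to the function $f$ of Theorem \ref{thm:lower}, and keep only the terms that belong to $\widehat G(Q,\mu,R)$.
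After cancelling $(\dim\mu)a^{-2\rho}$, we find that
\begin{equation}\label{eq:one-type}
\sum_{\pi\in\widehat G(Q,\mu,R)}m(\pi,\Gamma)\,\e^{2\lambda_\pi(H)}
\lesssim(\dim\mu)\,R^{\kappa(Q)}\,\Sigma_\Gamma(4\rho(H)+c_1).
\end{equation}
To prove the first assertion, we sum over $\mu$, using Lemma \ref{lem:type} and \eqref{eq:exponents}, and then over $Q$.

Suppose now that $\pi$ contains $\sigma$.
Then $\ell$ does not vanish on the $\sigma$-isotypic subspace.
Otherwise, since $G=\bar NLK$, it would vanish on the $G$-invariant subspace that this generates, which is dense in $\cH^\infty$.
So $\tau$ and $\sigma$ have a $K_M$-type in common.
On any $K_M$-type of $\tau$, the operator $-\sum\mathrm d\tau(X_k)^2$ is nonnegative.
By the Casimir identities in the proof of Lemma \ref{lem:type}, the Casimir eigenvalue of that type is then at least $|\Lambda|^2-|\rho_n+\rho_c|^2$.
Hence $|\Lambda|$ is bounded in terms of $\sigma$, and only a finite set of types $\mu$, depending on $\sigma$, can occur.
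Since $\kappa(Q)\leq\dim G/K$, the second assertion follows from \eqref{eq:one-type}.
\end{proof}

\section{The density hypotheses}

We return to the subgroups $\Gamma_i$ of $\Gamma_0$.
In this section, implied constants may depend on the sequence, on $\alpha$, and on the parameters shown as subscripts, but never on $i$.
For $\mathcal A\subseteq\widehat G$, put
\[
M_i(\mathcal A,p)\coloneqq\sum_{\pi\in\mathcal A,\ p(\pi)\geq p}m(\pi,\Gamma_i),
\]
and let $\mathcal S_E$ be the set of spherical $\pi\in\widehat G$ such that $E(\pi)\leq E$.

\begin{theorem}\label{thm:density}
Let $\alpha\in(0,1]$.
The following conditions are equivalent; each estimate is understood to hold for all $i$, all $p\in[2,\infty]$ and all $\varepsilon>0$.
\begin{itemize}
\item[1.] The weak injective radius property \eqref{eq:WIR} holds.
\item[2.] The estimate \eqref{eq:main} holds for all $R\geq1$.
\item[3.] (General density.) For every quasi-compact subset $\mathcal A$ of $\widehat G$,
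\[
M_i(\mathcal A,p)\lesssim_{\mathcal A,\varepsilon}V_i^{1-\alpha(1-2/p)+\varepsilon}.
\]
\item[4.] (Spherical density.) There exists $s\geq0$ such that, for all $E\geq0$,
\[
M_i(\mathcal S_E,p)\lesssim_\varepsilon(1+E)^sV_i^{1-\alpha(1-2/p)+\varepsilon}.
\]
\item[5.] For every $E\geq0$,
\[
M_i(\mathcal S_E,p)\lesssim_{E,\varepsilon}V_i^{1-\alpha(1-2/p)+\varepsilon}.
\]
\end{itemize}
When these conditions hold, we may take $s=\frac12\dim G/K$ in condition 4.
\end{theorem}

\begin{proof}
We write $V$, $\cN$, $\Theta$ and $\Sigma$ for the objects attached to $\Gamma_i$.
Let $D$ be a relatively compact fundamental domain for $\Gamma_0\backslash G$.
The sets $yD$, where $y$ runs over representatives of $\Gamma_i\backslash\Gamma_0$, make up a fundamental domain for $\Gamma_i\backslash G$.
Conjugation by an element of $D$ changes lengths by at most a constant $c_2$.
Therefore
\begin{equation}\label{eq:compare}
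\vol(D)\,V\cN(t-c_2)\leq\Theta(\{h:|h|\leq t\})\leq\vol(D)\,V\cN(t+c_2).
\end{equation}
Note also that $\cN(t)\leq\#\{\gamma\in\Gamma_0:|\gamma|\leq t\}$.

Assume condition 1, and put $T\coloneqq\max\{0,\alpha\log V-(c_1+c_2+1)/2\}$.
If $T>0$, we split the integral that defines $\Sigma$ into shells of unit width.
By \eqref{eq:Xi}, \eqref{eq:compare} and \eqref{eq:WIR},
\[
\Sigma(2T+c_1)\lesssim V\sum_{0\leq k\leq2T+c_1}(1+k)^{n_0}\e^{-k/2}\cN(k+1+c_2)\lesssim_\varepsilon V^{1+\varepsilon}.
\]
If $T=0$, the same bound follows from the trivial estimate for $\cN$.
Apply Theorem \ref{thm:multiplicities} to each of the $r$ elements $H=TH_j/(2\rho(H_j))$, for which $4\rho(H)=2T$.
If $p(\pi)\geq p$, then property (b) shows that, for at least one of them,
\[
\e^{2\lambda_\pi(H)}\geq\e^{(1-2/p)T}\gtrsim V^{\alpha(1-2/p)}.
\]
This proves condition 2.
In the same way, the second part of Theorem \ref{thm:multiplicities}, with $\sigma$ trivial, gives condition 4 with $s=\frac12\dim G/K$.

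The infinitesimal character is continuous on $\widehat G$ (see \cite{BD}), so $c$ is bounded on quasi-compact sets, and condition 2 implies condition 3.
If $h_1\in L^1(G)$ is the heat kernel of $G/K$ at time $1$, then $\mathcal S_E=\{\pi:\|\pi(h_1)\|\geq\e^{-E}\}$.
This set is quasi-compact by \cite[Proposition 3.3.7]{Dixmier}, so condition 3 implies condition 5.
Evidently condition 4 does too.

It remains to show that condition 5 implies condition 1.
We follow the argument by which Golubev and Kamber \cite{GK} derive condition 1 from condition 4, adding a convolution power that suppresses the large eigenvalues.
Fix a smooth, compactly supported, symmetric, $K$-bi-invariant probability density $\phi$ that is positive on $\Omega^2$.
By induction, there is $\theta\in(0,1)$ such that $\phi^{*j}\geq\theta^j$ on $\Omega$ for all $j\geq1$.
Take $\varepsilon\in(0,1)$ and $t\in[0,2\alpha\log V]$, and put
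\[
T\coloneqq(t+c_2)/2\qquad\text{and}\qquad j\coloneqq1+\lceil\varepsilon\log V\rceil.
\]
Observe that $\e^T\lesssim V^\alpha$.
Let $u$ be the indicator function of the set where $|g|\leq T+2\max_{b\in\Omega}|b|$, and let $w\coloneqq u*\phi^{*j}$.
Then $w$ is symmetric, since $K$-bi-invariant functions commute.

By the Cartan decomposition, every $h$ with $|h|\leq2T$ is a product $g_1g_2$ with $|g_1|,|g_2|\leq T$.
As $w\geq\theta^j\vol(\Omega)$ on $g_1\Omega$ and on $\Omega g_2$, we see that $w*w(h)\gtrsim\theta^{2j}$.
Writing $\hat u(\pi)$ for $\int_Gu\varphi_\pi\dd g$, we deduce from \eqref{eq:compare} that
\begin{equation}\label{eq:converse}
\theta^{2j}V\cN(t)\lesssim\int_Gw*w\dd\Theta
=\sum_{\pi\text{ spherical}}m(\pi,\Gamma_i)\,|\hat u(\pi)|^2|\hat\phi(\pi)|^{2j}.
\end{equation}
By \eqref{eq:Xi}, \eqref{eq:spherical} and integration in polar coordinates, there is $n_1$ such that
\[
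|\hat u(\pi)|^2\lesssim(1+T)^{n_1}\e^{T}\e^{(1-2/p(\pi))T}.
\]

Since $E(\pi)|\hat\phi(\pi)|\leq\|\Delta\phi\|_1$, where $\Delta$ is the Laplacian of $G/K$, we may choose $E$, depending on $\varepsilon$, so that $|\hat\phi(\pi)|\leq\e^{-1/\varepsilon}$ outside $\mathcal S_E$.
Further, $\sum m(\pi,\Gamma_i)|\hat\phi(\pi)|^2=\int\phi*\phi\dd\Theta\lesssim V$.
So the terms of \eqref{eq:converse} outside $\mathcal S_E$ contribute at most a multiple of
\[
(1+T)^{n_1}\e^{2T}V^{-2}V\lesssim(1+T)^{n_1}\e^T.
\]
We group the other terms according to the interval $[k\varepsilon,(k+1)\varepsilon)$ that contains $1-2/p(\pi)$.
By condition 5 and the bound $|\hat\phi|\leq1$, they contribute at most a multiple, depending on $\varepsilon$, of
\[
(1+T)^{n_1}\e^T\sum_{0\leq k\leq1/\varepsilon}V^{1-\alpha k\varepsilon+\varepsilon}\,V^{\alpha(k+1)\varepsilon}
\lesssim_\varepsilon\e^TV^{1+3\varepsilon}.
\]
Finally, $\theta^{-2j}\lesssim V^{2\varepsilon\log(1/\theta)}$, and $\theta$ does not depend on $\varepsilon$.
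Since $\varepsilon$ is arbitrary, \eqref{eq:WIR} follows.
\end{proof}

The implications from condition 1 to conditions 3 and 4 constitute the conjecture of Golubev and Kamber; the second of these, apart from the value of $s$, is Lutsko's theorem \cite{Lutsko}.
The implication from condition 5 to condition 2 makes no mention of lattice points.
It says that a density estimate for the bounded eigenvalues of the Laplacian on functions on $\Gamma_i\backslash G/K$ forces the same estimate for all representations, spherical or not, uniformly in the infinitesimal character.

\subsection{Optimality}
The power of $V_i$ in \eqref{eq:main} is the right one, in the sense that \eqref{eq:main} holds for a given $\alpha$ only if \eqref{eq:WIR} does.
When $p=2$, the quantity $M_i(\mathcal S_E,p)$ counts all the eigenvalues up to $E$, so Weyl's law shows that the value $s=\frac12\dim G/K$ cannot be lowered.
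If $G$ is split, then $d=\dim G/K$, and the power of $R$ in \eqref{eq:main} cannot be lowered either.
We do not claim that these powers are best possible for a fixed $p>2$.

\begin{remark}
Theorem \ref{thm:multiplicities} is unconditional.
Property \eqref{eq:WIR} holds for some $\alpha>0$ whenever the injectivity radii of the spaces $\Gamma_i\backslash G/K$ are bounded below by a multiple of $\log V_i$.
This is the case for principal congruence subgroups of large level in a cocompact arithmetic lattice, and so for these \eqref{eq:main} gives a power saving that is uniform over the unitary dual.
Whether one may take $\alpha=1$ for them is the counting problem of Sarnak and Xue, which we do not address.
Nor do we treat lattices that are not cocompact.
\end{remark}

\end{document}
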